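\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cX}{\mathcal X}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\KE}{\mathrm{KE}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\dGH}{d_{\mathrm{GH}}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\dtt}{\partial_t\partial_{\bar t}}
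\newcommand{\ep}{\varepsilon}
\newcommand{\ta}{\tilde\alpha}

\begin{document}

\title{On the rate of degeneration of K\"ahler--Einstein Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li, Wang and Xu proved that in a smoothing of a K-polystable $\QQ$-Fano variety by K\"ahler--Einstein manifolds, the metrics converge to the metric of the central fiber. We bound the rate of this convergence with an explicit rational exponent. When the total space is smooth, the exponent is determined by the minimal exponent of the singularities. If the central fiber has finite automorphism group, we determine the Weil--Petersson metric up to a bounded factor, for arbitrary singularities. For a class of conical singularities we also obtain the exact order of the Gromov--Hausdorff distance.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The moduli space of K\"ahler--Einstein Fano manifolds can be compactified by Gromov--Hausdorff limits or by K-polystable varieties. Li, Wang and Xu \cite{LWX19} showed that the two procedures agree; see also \cite{SSY}. Their Theorem 1.1 makes three assertions about a $\QQ$-Gorenstein smoothing of a K-polystable variety $X_0$. The nearby fibers are K-semistable. The K-polystable filling is unique. Finally, $X_0$ has a weak K\"ahler--Einstein metric, which is the Gromov--Hausdorff limit of the nearby fibers whenever these are K-polystable.

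The first two assertions now belong to an algebraic theory valid for all $\QQ$-Fano varieties (see \cite{Xu25}). This paper concerns the third. Its proof is by compactness, and it leaves open how fast the metrics converge and which invariant of the family governs the speed.

\subsection{Main results}
Let $\pi:\cX\to C$ be a family as in Theorem \ref{main} below, with fibers $X_t$ and an algebraic local coordinate $t$ at $0\in C$. Take $r$ large and divisible, and let $s_0,\dots,s_N$ be a frame of $\pi_*\mathcal O(-rK_{\cX/C})$ near $0$. We require the frame to be \emph{transverse}, meaning that the leading term of the motion of $X_t\subset\PP^N$ is not a projective transformation. This can always be arranged (Lemma \ref{frame}). Put
\[
\nu_t=\Big(\sum_i|s_i|^2\Big)^{-1/r},\qquad I(t)=\int_{X_t}\nu_t .
\]
By Proposition \ref{expansion} there are $\gamma\in\QQ_{>0}$, $k\in\ZZ_{\ge0}$ and $c>0$ with
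\begin{equation}\label{gamma}
\int_0^{2\pi}\log\frac{I(0)}{I(\rho e^{\sqrt{-1}\theta})}\,d\theta\ \sim\ c\,\rho^{2\gamma}|\log\rho|^k\qquad(\rho\to0).
\end{equation}
No K\"ahler--Einstein metric enters this definition. We write
\[
\lambda(t)=|t|^{\gamma}\,\big|\log|t|\big|^{k/2}.
\]
The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds for small $t$, with constants independent of $t$. We write $\dGH(X_t,X_0)$ for the Gromov--Hausdorff distance between the K\"ahler--Einstein metrics. The Weil--Petersson form $\omega_\WP$ measures the squared $L^2$ speed of these metrics.

\begin{thm}\label{main}
Let $\pi:\cX\to C$ be a flat projective family of $n$-dimensional varieties, $n\ge2$, over a smooth pointed curve $(C,0)$. Suppose
\begin{enumerate}
\item $-K_{\cX/C}$ is $\QQ$-Cartier and relatively ample;
\item $X_0$ is klt, and the other fibers are smooth and not isomorphic to $X_0$;
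\item all fibers are K-polystable.
\end{enumerate}
Then the following hold.
\begin{enumerate}[(i)]
\item We have
\[
\int_{|t|<\rho}\omega_\WP\lesssim\lambda(\rho)^2,\qquad
\dGH(X_t,X_0)\lesssim|t|^{\gamma/n}\big|\log|t|\big|^{(k+1)/2n}.
\]
\item If $\Aut(X_0)$ is finite, then
\[
\omega_\WP\asymp|t|^{2\gamma-2}\big|\log|t|\big|^{k}\sqrt{-1}\,dt\wedge d\bar t,\qquad
\dGH(X_t,X_0)\lesssim\lambda(t)^{1/n}.
\]
In particular $(\gamma,k)$ depends only on the family, and the Weil--Petersson distance from $t$ to $0$ in $C$ is $\asymp\lambda(t)$.
\item Suppose $\cX$ is smooth and $X_0$ is singular. Let $-\ta$ be the largest root of the reduced Bernstein--Sato polynomial of $t$ along $X_0$, so that $\ta$ is the minimal exponent, and let $m$ be the multiplicity of this root. Then
\[
(\gamma,k)=\begin{cases}(\ta-1,\ m-1)&\text{if }\ta<2,\\ (1,\ m)&\text{if }\ta=2,\\ (1,\ 0)&\text{if }\ta>2.\end{cases}
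\]
\end{enumerate}
\end{thm}

Apart from the exclusion of isotrivial families, the hypotheses are those of \cite[Theorem 1.1(iii)]{LWX19}. The singularities need not be isolated, and nothing is assumed about their tangent cones. As an example, let $\cX$ be smooth and let $X_0$ be nodal with finite automorphism group. Then $\ta=(n+1)/2$ and $m=1$. The density of $\omega_\WP$ has order $|t|^{-1}$ for $n=2$, order $|\log|t||$ for $n=3$, and order $1$ for $n\ge4$.

Our second result shows that the exponent $\gamma/n$ is attained. Call a singular point $p\in X_0$ \emph{conical} if it satisfies two conditions. First, $\cX$ is smooth at $p$, and in suitable coordinates $t$ is a weighted homogeneous polynomial of degree one with an isolated critical point. Second, the metric tangent cone of $X_0$ at $p$ has smooth cross-section. The local minimal exponent $\ta_p$ is then the sum of the weights.

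\begin{thm}\label{sharp}
In the setting of Theorem \ref{main}, suppose $\Aut(X_0)$ is finite. Then $\dGH(X_t,X_0)\gtrsim|t|^{(\ta_p-1)/n}$ for every conical point $p$. If $X_0$ is singular and all its singular points are conical, then
\begin{align*}
\dGH(X_t,X_0)&\asymp|t|^{(\ta-1)/n}&&\text{if }\ta<2,\\
|t|^{1/n}\lesssim\dGH(X_t,X_0)&\lesssim|t|^{1/n}\big|\log|t|\big|^{1/2n}&&\text{if }\ta=2.
\end{align*}
\end{thm}

For $n=2$ this covers every degeneration with smooth total space to a singular surface with finite automorphism group. The singularities are Du Val, and $\dGH\asymp|t|^{1/2h}$, where $h$ is the largest of their Coxeter numbers. In general, a weighted homogeneous germ which carries a Ricci-flat K\"ahler cone metric is its own tangent cone \cite{LWX21}. So for $n=3$, nodes and $A_2$ points \cite{LS14} are conical, and they give the exponents $1/3$ and $5/18$. Both occur on K-stable cubic threefolds \cite{LX19}.

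Two questions are not settled here. If $\Aut(X_0)$ is infinite, we prove only upper bounds. If $\ta>2$, our two bounds on $\dGH$ differ: for nodes in dimension $n\ge4$ they are $|t|^{(n-1)/2n}$ and $|t|^{1/n}$.

\bigskip

The proofs avoid any description of the metrics near the singularities. Their starting point is that the $L^2$ norm of a Kodaira--Spencer class on a Fano manifold is a critical value of an indefinite quadratic functional, in which only a volume form appears. At the critical point the integrand is nonnegative. The critical value is therefore \emph{monotone in the volume form} (Proposition \ref{mono}). Thus a $C^0$ bound on potentials suffices to compare $\omega_\WP$ with the explicit form $-\ddb\log I$.

When $\Aut(X_0)$ is finite, this $C^0$ bound is known. In general it is not available, and we use twisted K\"ahler--Einstein metrics instead. A continuity argument shows that a twist of size $\lambda(\rho)^2$ keeps the potentials bounded on the disc of radius $\rho$. A separate Riemannian estimate (Theorem \ref{GH}) turns an $L^2$ length $\ell$ into a Gromov--Hausdorff bound of order $\ell^{1/n}$.

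The paper is arranged as follows. Section \ref{s-pre} collects definitions and quoted results. Section \ref{s-mono} proves the monotonicity, and Section \ref{s-vol} studies the function $I$. Section \ref{s-GH} contains the Riemannian estimate. Section \ref{s-finite} treats finite automorphism groups, and Section \ref{s-cont} the general case. The main theorems are proved in Section \ref{s-proof}. The appendix contains a crude polynomial bound needed for Theorem \ref{main}(i).

\begin{rem}[Remarks on earlier work]
Continuity of the Weil--Petersson potential is due to \cite{LWX18}. Uniform bounds for K\"ahler--Einstein potentials in families are proved in \cite{SSY,PT}, and H\"older estimates along the fibers in \cite{GKSS}. The metric theory is extended to non-smoothable varieties in \cite{GSS2}, and a qualitative stability theorem for distances is proved in \cite{GSS1}. These works do not determine a rate in $t$. For certain surface singularities, gluing describes the nearby metrics in detail \cite{Spo14,BR15}. For bubbling in general see \cite{Sun}, and for the question of Weil--Petersson asymptotics see \cite{Spo25}.

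The model for Theorem \ref{main}(ii) is the Calabi--Yau case. There $\omega_\WP$ equals the curvature of the Hodge bundle \cite{Tia87}, and its asymptotics follow from Hodge theory \cite{Wan97,EFM18}. Lemma \ref{curv} is a version of Berndtsson's curvature formula \cite{Ber11}, and our use of horizontal lifts follows \cite{Sch12}. The relation between fiber integrals and the minimal exponent is due to Loeser for isolated singularities and to Davis, L\H{o}rincz and Yang \cite{DLY} in general.
\end{rem}

\section{Preliminaries}\label{s-pre}

We work over a small disc around $0$, and assume that $\dim\Aut(X_t)$ is constant for $t\ne0$. Let $\Phi=[s_0:\dots:s_N]:\cX\to\PP^N$. Put
\[
\psi=\frac1r\log\sum_i|s_i|^2,\qquad \nu=e^{-\psi},\qquad \Theta=-\dtt\log I .
\]

On the smooth locus of $\pi$, the vector $\partial_t$ defines a holomorphic section of the normal bundle $\Phi^*T\PP^N/T_{\cX/C}$. It is not zero, because the fibers vary. Write it as $t^{b-1}\mathbf v$ with $b\ge1$ and $\mathbf v|_{X_0}\not\equiv0$.

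\begin{defn}
The frame is \emph{transverse} if $\mathbf v|_{X_0}$ is not the normal part $\xi^\perp$ of a vector field $\xi\in\mathfrak{sl}(N+1)$.
\end{defn}

\begin{lem}\label{frame}
Algebraic transverse frames exist. If $\cX$ is smooth and $X_0$ is singular, then $b=1$.
\end{lem}
\begin{proof}
An equation of $X_0\subset\PP^N$ pulls back to a multiple of $t^b$ on the smooth locus of $\pi$, and hence on the normal variety $\cX$. By flatness, the embedded family is constant modulo $t^b$. If $b\ge2$, then $\cX$ is singular wherever $X_0$ is. This proves the second claim.

If $\mathbf v|_{X_0}=\xi^\perp$, replacing $s$ by $(1-t^b\xi/b)s$ increases $b$. But $b$ is at most the order of contact of the curve of Hilbert points with the orbit of $[X_0]$. This order is finite and is unchanged by the replacement, so the process stops.
\end{proof}

From now on we fix an algebraic transverse frame.

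\subsection{Lifts and the Weil--Petersson metric}
Let $(t,z)$ be local coordinates near a smooth fiber. A metric $\phi$ on $-K_{\cX/C}$ is the same as a family of volume forms $\mu=e^{-\phi}|dz|^2$. We write $\Ric\mu=\omega_\phi=\ddb\phi|_{X_t}$. A \emph{lift} is a smooth vector field $V=\partial_t+v^i\partial_i$ along $X_t$. The tensors $A^i_{\bar j}=\partial_{\bar j}v^i$ are exactly the representatives of the Kodaira--Spencer class. Put
\[
\dv_\mu V=\partial_iv^i-V\phi,\qquad(\dv_\mu A)_{\bar j}=\partial_iA^i_{\bar j}-\phi_iA^i_{\bar j},\qquad\tr A\bar A=A^i_{\bar j}\overline{A^j_{\bar i}} .
\]
We denote the contractions of a $(1,1)$-form $\beta$ with $V$ by $\beta_{V\bar j}$ and $\beta_{V\bar V}$, and those of $\ddb\phi$ by $\phi_{V\bar j}$ and $\phi_{V\bar V}$. Then
\begin{equation}\label{div}
\partial_{\bar j}\dv_\mu V=(\dv_\mu A)_{\bar j}-\phi_{V\bar j}.
\end{equation}
The function $\tr A\bar A$ involves no metric. If $A$ is \emph{symmetric} for a K\"ahler metric $g$, meaning $g_{i\bar k}A^i_{\bar j}=g_{i\bar j}A^i_{\bar k}$, then $\tr A\bar A=|A|_g^2$.

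When $\omega_\phi>0$, the \emph{horizontal lift} is defined by $\phi_{V\bar j}=0$. Its real and imaginary parts preserve the forms $\omega_\phi$ on the fibers, and its tensor $A$ is symmetric for $\omega_\phi$ (see \cite{Sch12}).

Let $\mu_\KE$ be the K\"ahler--Einstein volume form of mass one. By definition,
\[
\omega_\WP=W\sqrt{-1}\,dt\wedge d\bar t,\qquad W(t)=\min_V\int_{X_t}|A|^2_{\KE}\,\mu_\KE .
\]
As $\dim\Aut(X_t)$ is constant, $W$ does not depend on the choice of K\"ahler--Einstein metric, and these metrics can be chosen locally to depend smoothly on $t\neq0$ \cite{FS90}. The horizontal lift of such a family has $\dv_{\mu_\KE}V=0$, so $\dv_{\mu_\KE}A=0$ by \eqref{div}. Being symmetric, $A$ is then harmonic, and it attains the minimum.

Use this lift to trivialize the family along a path in the punctured disc. We get a path of Einstein metrics $g_s$ with a fixed volume form, and $\int\|\dot g_s\|_{L^2}\,ds$ is a constant multiple of the Weil--Petersson length.

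\subsection{Quoted results}
For a bounded $\omega_\psi$-psh function $\chi$ on $X_t$, let $\MA(\chi)$ be its Monge--Amp\`ere probability measure. Let $E$ be the primitive of $\MA$ with $E(0)=0$, and put $J(\chi)=\int\chi\MA(0)-E(\chi)\ge0$. We use the inequalities \cite{Din88,BBEGZ}
\begin{equation}\label{IJ}
\int\chi\,\big(\MA(0)-\MA(\chi)\big)\le(n+1)J(\chi),\qquad J(a\chi)\le a^{1+1/n}J(\chi)\quad(0\le a\le1).
\end{equation}
For $0\le\ep\le1/2$ define
\begin{equation}\label{ding}
D_\ep(t)=\inf_\chi\Big(-(1-\ep)E(\chi)-\log\int_{X_t}e^{-(1-\ep)\chi}\nu_t\Big).
\end{equation}
For $\ep=0$ this is the Ding functional. It is minimized by the K\"ahler--Einstein potentials, which are bounded also on $X_0$ \cite{BBEGZ}.

\begin{thm}\label{known}
In the setting of Theorem \ref{main}, the following hold.
\begin{enumerate}[(a)]
\item \textup{(\cite[Appendix]{LWX18}, \cite{DGG,PT})} As $t\to0$, $\nu_t\to\nu_0$ weakly on $\PP^N$. For some $q>1$, the density of $\nu_t$ with respect to $\MA(0)$ is uniformly bounded in $L^q(\MA(0))$. Moreover $\int(\sup\chi-\chi)\MA(0)\lesssim1$ for all $\omega_\psi$-psh functions $\chi$ on $X_t$.
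\item \textup{(\cite{LWX19,DS14})} We have $\dGH(X_t,X_0)\to0$. Let $Z$ be the locally closed subset of the Hilbert scheme of $\PP^N$ which parametrizes $r$-anticanonically embedded smoothable K-semistable $\QQ$-Fano varieties. K-polystable orbits are closed in $Z$. For an $L^2$-orthonormal basis $s'$ of $H^0(-rK_{X_t})$ we have $\mu_\KE\asymp(\sum|s_i'|^2)^{-1/r}$, and the corresponding Hilbert points lie in a compact subset of $Z$.
\item \textup{(\cite[Theorem 1.1]{LWX18})} The function $D_0$ is continuous at $0$.
\item \textup{(\cite{SSY}, \cite[Theorem B]{PT})} If $\Aut(X_0)$ is finite, then $\mu_\KE\asymp\nu$. The convergence in (b) is then compatible with convergence of points in $\cX$, and it is smooth away from the singularities of $X_0$.
\end{enumerate}
\end{thm}

Part (c) expresses the continuity of the K\"ahler--Einstein Deligne metric on the CM line bundle, relative to the continuous Deligne metric of $\psi$. Changing $r$ changes $\nu_t$ and $\omega_\psi$ by bounded factors, so $q$ does not depend on $r$. We assume $r>4q/(q-1)$.

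\section{Monotonicity of the Kodaira--Spencer norm}\label{s-mono}

In this section we fix a smooth fiber $X=X_t$.

\begin{lem}\label{curv}
Let $\mu=e^{-\phi}$ be a smooth family of volume forms, $V$ a lift, and $f=\dv_\mu V$. Then
\[
\partial_t\int_X\mu=\int_Xf\mu,\qquad\dtt\int_X\mu=\int_X\big(|f|^2-\phi_{V\bar V}-\tr A\bar A\big)\mu .
\]
In particular,
\begin{equation}\label{theta}
I\Theta=\int_X\big(\psi_{V\bar V}+\tr A\bar A-|\dv_\nu V-\partial_t\log I|^2\big)\nu .
\end{equation}
\end{lem}
\begin{proof}
Extend $V$ to the nearby fibers. For any function $h$ we have $\partial_t\int h\mu=\int(Vh+fh)\mu$. So the second derivative is $\int(\bar Vf+|f|^2)\mu$. The functions $w^i=\bar Vv^i$ define a global vertical vector field, and $\partial_iw^i=\bar V\partial_iv^i+\tr A\bar A$. Also $\bar VV\phi=\phi_{V\bar V}+w^i\phi_i$. Hence
\[
\bar Vf=\dv_\mu w-\phi_{V\bar V}-\tr A\bar A,
\]
and the divergence integrates to zero.
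\end{proof}

Let $\beta\ge0$ be a closed $(1,1)$-form near $X$ in $\cX$, with $\beta|_X>0$. Call a volume form $\mu$ on $X$ \emph{admissible} if $\Ric\mu>\beta|_X$. Consider the functional
\begin{equation}\label{S}
V\longmapsto\int_X\big(\tr A\bar A+\beta_{V\bar V}\big)\mu
\end{equation}
on lifts. Integration by parts shows that $V$ is critical exactly when the $(0,1)$-form with components $\sigma(V)_{\bar j}=(\dv_\mu A)_{\bar j}-\beta_{V\bar j}$ vanishes.

\begin{prop}\label{mono}
For admissible $\mu$, the functional \eqref{S} has a unique critical point, and its tensor $A$ is symmetric for the K\"ahler form $\Ric\mu-\beta|_X$. The critical values $S_\beta(\mu)$ satisfy
\[
S_\beta(\mu_1)\le\sup_X\frac{\mu_1}{\mu_0}\cdot S_\beta(\mu_0)
\]
for all admissible $\mu_0,\mu_1$.
\end{prop}
\begin{proof}
Let $g$ be the metric $\Ric\mu-\beta|_X$. Write $\mu=e^{-\phi}$, and $\beta=\ddb B$ locally. Then
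\begin{equation}\label{sigma}
\sigma(V)=\bar\partial\big(\partial_iv^i-\phi_iv^i-\partial_tB\big)+g_{i\bar j}v^id\bar z^j .
\end{equation}
Adding a vertical field $w$ to $V$ therefore changes $\sigma$ by $\alpha-\bar\partial\bar\partial^*\alpha$. Here $\alpha=g_{i\bar j}w^id\bar z^j$, and the adjoint is taken with respect to $g$ and $\mu$.

H\"ormander's estimate for $(n,0)$-forms with values in $-K_X$ reads
\begin{equation}\label{horm}
\int_X|h|^2\mu\le\int_X|\bar\partial h|^2_{\Ric\mu}\,\mu\qquad\text{if }\int_Xh\mu=0 .
\end{equation}
Since $\Ric\mu>g$, the nonzero eigenvalues of $\Box=\bar\partial^*\bar\partial$ on functions exceed $1$. Hence $1-\bar\partial\bar\partial^*$ is invertible on smooth $(0,1)$-forms, with inverse $1+\bar\partial(1-\Box)^{-1}\bar\partial^*$. So there is a unique critical point, and it depends smoothly on $\mu$. Applying $\bar\partial$ to \eqref{sigma} gives $\bar\partial(g_{i\bar j}v^id\bar z^j)=0$, which is the symmetry of $A$. In particular, the integrand of \eqref{S} is nonnegative at the critical point.

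The forms $\mu_s=\mu_0^{1-s}\mu_1^s$ are admissible. When we differentiate $S_\beta(\mu_s)$, the variation of the critical point contributes nothing. Thus
\[
\frac d{ds}S_\beta(\mu_s)=\int_X\big(\tr A\bar A+\beta_{V\bar V}\big)\log\frac{\mu_1}{\mu_0}\ \mu_s\le\sup_X\log\frac{\mu_1}{\mu_0}\cdot S_\beta(\mu_s).
\]
Integrating over $s\in[0,1]$ finishes the proof.
\end{proof}

We write $S_\ep$ for $S_\beta$ with $\beta=\ep\ddb\psi$ and $0<\ep<1$.

\begin{cor}\label{compare}
The following hold, for any frame.
\begin{enumerate}[(a)]
\item $S_\ep(\mu)\le\sup(\mu/\nu)\,I\Theta$ for every admissible $\mu$.
\item $W\le\sup(\mu_\KE/\nu)\,I\Theta$.
\item There is a lift with $\tr A\bar A\ge0$ and
\[
\int_X\big(\tr A\bar A+\psi_{V\bar V}+|\dv_\nu V-\partial_t\log I|^2\big)\nu\le3I\Theta .
\]
\end{enumerate}
\end{cor}
\begin{proof}
Let $V$ be the critical point for $\nu$. By \eqref{div}, $\partial_{\bar j}\dv_\nu V=-(1-\ep)\psi_{V\bar j}$. Since $\ddb\psi\ge0$ on the total space, \eqref{horm} and the Cauchy--Schwarz inequality give
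\[
\int|\dv_\nu V-\partial_t\log I|^2\nu\le(1-\ep)^2\int\psi_{V\bar V}\,\nu .
\]
As $1-(1-\ep)^2\ge\ep$, formula \eqref{theta} yields $S_\ep(\nu)\le I\Theta$. Now (a) follows from Proposition \ref{mono}, and (c) follows by taking $\ep=1/2$.

For small $\ep$, the form $\mu_\KE$ is admissible. Then $S_\ep(\mu_\KE)$ is at least the squared $L^2$ norm of a Kodaira--Spencer representative in the metric $\omega_\KE-\ep\omega_\psi$. Letting $\ep\to0$ in (a) proves (b).
\end{proof}

\section{Asymptotics of the Fubini--Study volume}\label{s-vol}

\subsection{The exponents}
For a smooth function $\chi$ on $\cX$, put $I_\chi(t)=\int_{X_t}\chi\nu_t$. Barlet's theorem \cite{Bar82,BaM89} concerns the fiber integral of a smooth compactly supported $(n,n)$-form on an irreducible $(n+1)$-dimensional space over a disc. It says that this integral has a termwise differentiable asymptotic expansion in the monomials
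\[
\rho^{a}e^{\sqrt{-1}l\theta}(\log\rho)^j,\qquad t=\rho e^{\sqrt{-1}\theta}.
\]
The exponents $a$ are rational with bounded denominators, and for each $a$ only finitely many $(l,j)\in\ZZ\times\ZZ_{\geq0}$ occur.

This applies to $I_\chi$. On a local index one cover, $\nu$ is a smooth multiple of $\Omega\wedge\bar\Omega$, where $\Omega$ generates the relative canonical sheaf. The cover is smooth over $t\ne0$, so some $t^M\Omega$ comes from a K\"ahler differential. Since $I(t)\to I(0)>0$, the functions $\log I$ and $\Theta$ have expansions of the same kind.

\begin{prop}\label{expansion}
There are $\gamma\in\QQ\cap(0,b]$, $k\in\ZZ_{\ge0}$ and a nonzero trigonometric polynomial $P\ge0$ such that
\[
\Theta=\big(P(\theta)+o(1)\big)\frac{\lambda^2}{\rho^2},\qquad|\partial_tI|^2=O(1)+o\Big(\frac{\lambda^2}{\rho^2}\Big).
\]
Moreover \eqref{gamma} holds.
\end{prop}
\begin{proof}
We have $r\psi_{V\bar V}=|d\Phi(V)|^2\ge|t^{b-1}\mathbf v|^2$ for every lift. So Corollary \ref{compare}(c) gives $\Theta\gtrsim\rho^{2b-2}$. Hence the expansion of $\Theta$ has a nonzero leading term. This defines $P\geq0$, $k$ and $\gamma\le b$.

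The function $-\log I$ is continuous, and subharmonic for $t\ne0$. It is therefore subharmonic on the disc, with no mass at $0$. Thus $\Theta$ is integrable, so $\gamma>0$, and Jensen's formula gives \eqref{gamma}.

Finally, the part of the expansion of $\log I$ of order less than $2\gamma$ is harmonic and bounded, so it is a polynomial in $t,\bar t$. Hence $|\partial_tI|\lesssim1+\rho^{2\gamma-1}|\log\rho|^j$ for some $j$, which implies the second estimate.
\end{proof}

\subsection{Smooth total space}
\begin{prop}\label{minexp}
Assertion (iii) of Theorem \ref{main} holds.
\end{prop}
\begin{proof}
Let $M_\chi(\rho)$ be the mean of $I_\chi$ over the circle $|t|=\rho$. We compute in two ways the largest order of growth of $1+|\dtt M_\chi|$ as $\chi$ varies.

For $\chi>0$, apply Lemma \ref{curv} to $\mu=\chi\nu$ and the lift of Corollary \ref{compare}(c). The terms $|V\log\chi|^2$ and $|(\log\chi)_{V\bar V}|$ are $\lesssim1+\psi_{V\bar V}$, because $\ddb(\psi+|t|^2)$ is a K\"ahler form on $\cX$. Therefore
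\[
|\dtt I_\chi|\lesssim1+\Theta+|\partial_tI|^2\lesssim1+\lambda^2/\rho^2 .
\]
By linearity this holds for all $\chi$. On the other hand $-\dtt I=I\Theta-|\partial_tI|^2/I$. By Proposition \ref{expansion}, the largest order of growth is thus $1+\lambda^2/\rho^2$, and it is attained at $\chi=1$.

Next consider the Archimedean zeta function $\int|t|^{2s}I_\chi(t)\sqrt{-1}\,dt\wedge d\bar t$, for compactly supported $\chi$. By \cite[Theorem 1.1]{DLY}, its quotient by $\Gamma(s+1)$ has largest pole $-\ta$ as $\chi$ varies, and this pole has order $m$. A term $\rho^{2a}(\log\rho)^j$ of $M_\chi$ produces a pole of order $j+1$ at $s=-1-a$. Discard the terms with $a\in\ZZ$ and $j=0$, which are smooth. The dominant remaining term is then $\rho^{2\ta-2}(\log\rho)^j$, where $j=m-1$ if $\ta\notin\ZZ$ and $j=m$ if $\ta\in\ZZ$. We have $\ta>1$, as $X_0$ has rational singularities \cite{Sai93}. Hence
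\[
1+\rho^{2\gamma-2}|\log\rho|^k\asymp1+\rho^{2\ta-4}|\log\rho|^j .
\]
This settles the case $\ta\le2$. If $\ta>2$, the left side is bounded, while $\gamma\le b=1$ by Lemma \ref{frame}. So $(\gamma,k)=(1,0)$.
\end{proof}

\section{Gromov--Hausdorff distance along a path of metrics}\label{s-GH}

This section is purely Riemannian. Its implied constants depend only on $n$, $R$ and $v$.

\begin{thm}\label{GH}
Let $g_s$, $s\in[0,1]$, be a piecewise smooth path of metrics on a closed connected manifold of dimension $2n\ge4$. Suppose they have the same volume form, total volume at least $v$, diameter at most $R$, and $\Ric\ge0$. Then
\[
\dGH(g_0,g_1)\lesssim\ell^{1/n},\qquad\text{where }\ \ell=\int_0^1\|\dot g_s\|_{L^2(g_s)}\,ds .
\]
\end{thm}

We use some standard consequences of the hypotheses. Balls of radius $\rho\le R$ have volume $\asymp\rho^{2n}$, and the Sobolev inequality with exponent $2n/(n-1)$ holds uniformly. For bounded $\tau$, the heat semigroup $P_\tau$ has kernel $p_\tau(x,y)\lesssim\tau^{-n}e^{-d(x,y)^2/5\tau}$ \cite{LY86}. It satisfies $|\nabla P_\tau u|\le P_\tau|\nabla u|$, $|\nabla P_\tau u|\le\tau^{-1/2}\|u\|_\infty$, and the inequality of Bakry and Ledoux \cite{BL06}:
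\begin{equation}\label{BL}
|\nabla P_\tau u|^2+\frac\tau n(\Delta P_\tau u)^2\le P_\tau|\nabla u|^2 .
\end{equation}

\begin{proof}
Put $\delta=\ell^{1/n}$, which we may assume to be small and positive. Let $F$ be a $1$-Lipschitz function for $g_0$. Steps 1 and 2 produce a set $\mathcal E$ of volume at most $\delta^{2n}$ and a uniform constant $K$ such that
\begin{equation}\label{almost}
|F(x)-F(y)|\le d_1(x,y)+K\delta\qquad(x,y\notin\mathcal E).
\end{equation}

\emph{Step 1: transporting $F$.} Let $u_0=P_{\delta^2}F$, computed with $g_0$. By \eqref{BL}, we have $|\nabla u_0|\le1$, $|\Delta_0u_0|\lesssim\delta^{-1}$ and $|u_0-F|\lesssim\delta$. Since the volume form is fixed, we can define $u_s$ by
\[
\Delta_su_s=\Delta_0u_0,\qquad\int u_s=\int u_0 .
\]
Differentiating the weak form of this equation gives $\int|\nabla\dot u|^2=\int\dot g(\nabla u,\nabla\dot u)$. Hence
\begin{equation}\label{udot}
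\|\nabla\dot u\|_2\le\|\dot g\|_2\,\|\nabla u\|_\infty .
\end{equation}
Put $h_s=(|\nabla u_s|_{g_s}-1)_+$. The identity $u=P_{\delta^2}u-\int_0^{\delta^2}P_\tau\Delta u\,d\tau$ for $g_s$ gives
\[
|u_s-P_{\delta^2}u_s|\lesssim\delta,\qquad\|\nabla u_s\|_\infty\lesssim1+\delta^{-n}\|h_s\|_2 .
\]
By \eqref{udot}, therefore, $\frac d{ds}\|h_s\|_2\lesssim\|\dot g\|_2\,(1+\|h_s\|_2/\ell)$ almost everywhere. As $h_0=0$, Gronwall's lemma gives $\|h_s\|_2\lesssim\ell$, and then $\|\nabla u_s\|_\infty\lesssim1$.

Now \eqref{udot} and the Sobolev inequality give $\|u_1-u_0\|_{2n/(n-1)}\lesssim\delta^n$. By Chebyshev's inequality, $|u_1-F|\lesssim\delta$ outside a set $\mathcal E$ of volume at most $\delta^{2n}$.

\emph{Step 2: $u=u_1$ is almost $1$-Lipschitz.} We use the metric $g_1$ and write $h=h_1$. Let $c:[0,L]\to M$ be a unit speed minimizing geodesic from $x$ to $y$ in our manifold $M$. Put
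\[
w(\tau)=\delta^{3/5}\big(\delta+\min(\tau,L-\tau)\big)^{2/5},\qquad U(\tau)=\big(P_{w(\tau)^2}u\big)(c(\tau)).
\]
Then $w(0)=w(L)=\delta$ and $\int(w')^2\lesssim\delta$. Also $\int w^{1-2n}\lesssim\delta^{2-2n}$, because $2(2n-1)/5>1$. Since $|\nabla u|^2\le1+O(h)$, inequality \eqref{BL} gives
\[
|U'|\le\big(1+4n(w')^2\big)^{1/2}\big(P_{w^2}|\nabla u|^2\big)^{1/2}\le1+2n(w')^2+O(P_{w^2}h).
\]
We have $\int_0^L(P_{w^2}h)(c(\tau))\,d\tau=\langle h,Q\rangle$, where $Q=\int_0^Lp_{w(\tau)^2}(c(\tau),\cdot)\,d\tau$. By the semigroup property,
\[
\|Q\|_2^2\lesssim\iint_{w(\tau')\le w(\tau)}w(\tau)^{-2n}e^{-(\tau-\tau')^2/10w(\tau)^2}d\tau'd\tau\lesssim\int w^{1-2n}\lesssim\delta^{2-2n}.
\]
So $\langle h,Q\rangle\lesssim\delta^n\delta^{1-n}=\delta$. Thus $|u(x)-u(y)|\le L+O(\delta)$, and \eqref{almost} follows. The same statement holds with $g_0$ and $g_1$ exchanged.

\emph{Step 3: a correspondence.} Enlarge $K$ so that balls of radius $K\delta$ have volume greater than $2\delta^{2n}$. Say $x\sim y$ if $B_0(x,3K\delta)\cap B_1(y,3K\delta)$ has volume greater than $\delta^{2n}$.

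Given $x$, apply \eqref{almost} to $F=d_0(x,\cdot)$ and choose $y\in B_0(x,K\delta)\setminus\mathcal E$. Then $B_1(y,K\delta)\setminus\mathcal E\subset B_0(x,3K\delta)$, so $x\sim y$. By symmetry, every $y$ is related to some $x$.

If $x\sim y$ and $x'\sim y'$, each of the two intersections contains a point outside $\mathcal E$. Applying \eqref{almost} to these points gives $d_0(x,x')\le d_1(y,y')+13K\delta$. The reverse inequality follows by symmetry. So the correspondence has distortion at most $13K\delta$.
\end{proof}

\section{Central fibers with finite automorphism group}\label{s-finite}

In this section $\Aut(X_0)$ is finite, so $\mu_\KE\asymp\nu$.

\subsection{Comparison with the Fubini--Study volume}
\begin{prop}\label{WTheta}
We have $W\asymp\Theta$.
\end{prop}
\begin{proof}
Corollary \ref{compare}(b) gives $W\lesssim\Theta$. For the converse, let $V$ be the K\"ahler--Einstein horizontal lift. The Lie derivatives $\dot s_l=Vs_l-r(\partial_iv^i)s_l$ are smooth sections of $-rK_{X_t}$. Since $\dv_{\mu_\KE}A=0$, they satisfy
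\[
\partial_{\bar j}\dot s_l=A^i_{\bar j}\nabla_is_l ,
\]
where $\nabla$ is the K\"ahler--Einstein connection. In the K\"ahler--Einstein norms $\sum|s_l|^2\asymp1$, so $|\nabla s_l|\lesssim1$ by the gradient estimate \cite[Proposition 2.1]{DS14}. H\"ormander's estimate then gives a constant matrix $\xi$ with $\|\dot s-\xi s\|_{L^2}^2\lesssim W$.

The tangent vector $d\Phi(V)$ is represented by $\dot s$. After removing the trace of $\xi$ and viewing it as a vector field on $\PP^N$, we get
\begin{equation}\label{xi}
\int_{X_t}|d\Phi(V)-\xi|^2\nu\lesssim W .
\end{equation}
The normal part of $d\Phi(V)-\xi$ is $t^{b-1}\mathbf v-\xi^\perp$. Fix a small coordinate ball in the smooth locus of $X_0$, and consider the map $(a,\xi)\mapsto a\mathbf v-\xi^\perp$ from $\CC\oplus\mathfrak{sl}(N+1)$ to normal fields on this ball. It is injective, because the frame is transverse and $\Aut(X_0)$ is finite. So it is uniformly injective in $L^2$ on the nearby balls in $X_t$.

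Thus \eqref{xi} implies $|\xi|^2\lesssim W$, and then $\int\psi_{V\bar V}\,\nu\lesssim W$. By \eqref{theta},
\[
I\Theta\le\int\big(\psi_{V\bar V}+|A|^2_\KE\big)\nu\lesssim W.\qedhere
\]
\end{proof}

\subsection{Comparison with Hodge metrics}
It remains to show that the polynomial $P$ of Proposition \ref{expansion} has no zero.

\begin{prop}\label{radial}
We have $\Theta\asymp\lambda^2/|t|^2$.
\end{prop}
\begin{proof}
For a unit vector $a\in\CC^{N+1}$, put $s_a=\sum a_is_i$ and $h_a=|s_a|^2/\sum|s_i|^2\le1$. For $0\le\eta\le1$ let
\[
I_{a,\eta}=\int_{X_t}(h_a+\eta)^{-1/r}\nu\gtrsim1,\qquad G_{a,\eta}=-I_{a,\eta}\,\dtt\log I_{a,\eta}.
\]
For almost every $a$, the divisor $\{s_a=0\}\cap X_t$ is smooth for all small $t\ne0$. At such $t$ we have $G_{a,\eta}\to G_{a,0}$ as $\eta\to0$. Indeed, near the divisor there are smooth fiber coordinates in which $h_a$ does not depend on $t$, and dominated convergence applies.

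For $\eta>0$, the measure $(h_a+\eta)^{-1/r}\nu\gtrsim\mu_\KE$ comes from another frame. So Corollary \ref{compare}(b) and Proposition \ref{WTheta} give
\begin{equation}\label{Glow}
G_{a,\eta}\gtrsim\Theta,\qquad\text{and hence}\qquad G_{a,0}\gtrsim\Theta .
\end{equation}

\emph{Step 1: $G_{a,0}$ is comparable to a function of $|t|$.} Let $Y_t=\{y^r=s_a\}$ be the cyclic cover of $X_t$ in the total space of $-K_{X_t}$. Then $\Omega=1/y$ is a holomorphic $n$-form on $Y_t$. It spans its eigenspace in $H^{n,0}(Y_t)$, and its squared Hodge norm is a constant multiple of $I_{a,0}$.

By Griffiths transversality, $\nabla_t\Omega=c\,\Omega+\Omega'$ with $\Omega'$ primitive of type $(n-1,1)$. By the Hodge--Riemann relations, $G_{a,0}$ is a constant multiple of
\[
\|\Omega'\|^2=\|\Omega\wedge\nabla_t\Omega\|^2/\|\Omega\|^2 ,
\]
where the wedge is taken in $\Lambda^2H^n_{\rm prim}(Y_t)$. Both $\Omega$ and $\Omega\wedge\nabla_t\Omega$ are algebraic sections of polarized variations of Hodge structure. By the regularity theorem and Schmid's norm estimates \cite[Theorem 6.6]{Sch73}, the norm of a nonzero such section is comparable to a power of $|t|$ times a power of $|\log|t||$. This proves the claim.

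Averaging \eqref{Glow} over circles and using Proposition \ref{expansion}, we obtain
\begin{equation}\label{liminf}
\liminf_{t\to0}\ |t|^2\lambda^{-2}G_{a,0}>0\qquad\text{for almost every }a .
\end{equation}

\emph{Step 2: the mean $\EE\,G_{a,0}$ over $a$ is $\lesssim\Theta$.} Fix $t_0\ne0$. Multiplying the frame by $e^{c(t-t_0)}$ does not change $\nu$, $\Theta$ or $G_{a,\eta}$ at $t_0$. So we may assume $\partial_tI(t_0)=0$. By unitary invariance $\EE\,I_{a,\eta}=c_\eta I$, with $c_\eta$ bounded. Thus for $\eta>0$ we have, at $t_0$,
\[
\EE\,G_{a,\eta}=c_\eta I\Theta+\EE\big(|\partial_tI_{a,\eta}|^2/I_{a,\eta}\big).
\]
Take $V$ from Corollary \ref{compare}(c), and put $B=|d\Phi(V)|+|\dv_\nu V|$. Then $\int B^2\nu\lesssim\Theta$. Since $|Vh_a|\lesssim h_a^{1/2}|d\Phi(V)|$, we have
\[
|\partial_tI_{a,\eta}|\lesssim\int h_a^{-p}B\,\nu,\qquad p=\frac12+\frac1r<1 .
\]

We claim that $\EE\,(h_a(x)h_a(y))^{-p}\lesssim d^{-4/r}$, where $d$ is the Fubini--Study distance from $x$ to $y$. By homogeneity we may take $a$ Gaussian. The mean then becomes that of $|\zeta_1|^{-2p}|\zeta_1\cos d+\zeta_2\sin d|^{-2p}$, for independent complex Gaussians $\zeta_1,\zeta_2$. Integration in $\zeta_2$ bounds the second factor by a multiple of $\max(|\zeta_1|\cos d,\sin d)^{-2p}$. Integration in $\zeta_1$ then gives $O(d^{2-4p})$, as claimed.

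As $X_t$ has fixed degree, its intersection with a ball of radius $d$ in $\PP^N$ has volume $\lesssim d^{2n}$. By Theorem \ref{known}(a), H\"older's inequality and our choice of $r$, it follows that $\sup_x\int d(x,y)^{-4/r}\nu(y)\lesssim1$. Schur's test now gives
\[
\EE\,|\partial_tI_{a,\eta}|^2\lesssim\int B^2\nu\lesssim\Theta .
\]
So $\EE\,G_{a,\eta}\lesssim\Theta$, uniformly in $\eta$ and $t_0$. Fatou's lemma gives $\EE\,G_{a,0}\lesssim\Theta$.

A second application of Fatou's lemma, together with \eqref{liminf}, shows that $\liminf_{t\to0}|t|^2\lambda^{-2}\Theta>0$. The upper bound is in Proposition \ref{expansion}.
\end{proof}

\section{Continuity method}\label{s-cont}

We now allow $\Aut(X_0)$ to be arbitrary. Let $t\ne0$ and $0<\ep\le1/2$. Since $X_t$ is K\"ahler--Einstein, Aubin's equation
\[
\mu:=\MA(\chi)=e^{-(1-\ep)\chi}\nu
\]
has a unique solution $\chi=\chi_{t,\ep}$, which attains the infimum in \eqref{ding} \cite{BM87,BBEGZ}. Its linearization is invertible, so $\chi$ depends smoothly on $t$. Let $\phi=\psi+\chi$, let $V$ be the horizontal lift of $\phi$, and put
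\[
W_\ep=\int\big(|A|^2_{\omega_\phi}+\ep\psi_{V\bar V}\big)\mu,\qquad\hat\nu=\frac\nu I,\qquad H=\int\log\frac\mu{\hat\nu}\ \mu .
\]
All constants in this section are independent of $\ep$ as well as of $t$.

The lift $V$ preserves $\mu$, so $\dv_\mu V=0$. The weight of $\mu$ is $(1-\ep)\phi+\ep\psi$, so \eqref{div} gives $(\dv_\mu A)_{\bar j}=\ep\psi_{V\bar j}$. Thus $V$ is the critical point of Proposition \ref{mono}, and Corollary \ref{compare}(a) yields
\begin{equation}\label{Wep}
W_\ep=S_\ep(\mu)\le\sup(\mu/\hat\nu)\,\Theta .
\end{equation}

Since $\int\mu=1$, Lemma \ref{curv} gives $(1-\ep)\int\phi_{V\bar V}\,\mu=-W_\ep$. The usual formula for the second variation of $E$ is $\dtt E(\chi)=\int\phi_{V\bar V}\,\mu-\kappa$, where $\kappa\ge0$ is the normalized fiber integral of $(\ddb\psi)^{n+1}$. Hence $\dtt D_\ep=W_\ep+(1-\ep)\kappa$. The same computation with $\ep=0$ gives $\dtt D_0=W+\kappa$. Therefore
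\begin{equation}\label{diff}
\dtt(D_\ep-D_0)\le W_\ep-W .
\end{equation}

\begin{lem}\label{start}
We have $D_\ep\ge D_0$. There is a constant $\Lambda$ such that, for every $\ep$,
\[
\limsup_{t\to0}(D_\ep-D_0)\le\Lambda\ep,\qquad\limsup_{t\to0}H\le\Lambda .
\]
\end{lem}
\begin{proof}
Use $(1-\ep)\chi$ as a test function for $D_0$. By \eqref{IJ},
\begin{equation}\label{Jbound}
D_\ep-D_0\ge(1-\ep)J(\chi)-J((1-\ep)\chi)\ge\frac\ep{2n}J(\chi)\ge0 .
\end{equation}

Let $\chi_0$ be a K\"ahler--Einstein potential on $X_0$. By \cite{CGZ}, it is the decreasing limit of the restrictions of smooth $\omega_{\rm FS}/r$-psh functions on $\PP^N$. For each of these functions, the expression in \eqref{ding} is continuous at $t=0$, by Theorem \ref{known}(a). Passing to the decreasing limit, we get
\[
\limsup_{t\to0}D_\ep(t)\le D_0(0)+2\ep\|\chi_0\|_\infty .
\]
Together with Theorem \ref{known}(c), this proves the first bound.

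By \eqref{Jbound} it follows that $\limsup_{t\to0}J(\chi)\lesssim1$. Jensen's inequality, Theorem \ref{known}(a) and \eqref{IJ} give
\[
H\le\int\log\frac\mu{\hat\nu}\,(\mu-\hat\nu)=(1-\ep)\int\chi\,(\hat\nu-\mu)\le\sup\chi-\int\chi\mu\le(n+1)J(\chi)+O(1).
\]
This proves the second bound.
\end{proof}

\begin{lem}\label{step}
At any $t\ne0$ where $H\le\Lambda+2$, we have $W_\ep\lesssim\Theta$ and $|\partial_tH|^2\lesssim\Theta/\ep$.
\end{lem}
\begin{proof}
We first show that $\mu\asymp\hat\nu$. Since $\Ric\omega_\phi\ge\omega_\phi/2$, the Green function of $\omega_\phi$ has a uniform lower bound \cite{BM87}. As $-\chi$ is $\omega_\phi$-psh, this gives $\sup(-\chi)\le\int(-\chi)\mu+O(1)$. In other words $\sup\log(\mu/\hat\nu)\le H+O(1)$, so $\mu\lesssim\hat\nu$.

The set $\{\mu\ge\hat\nu/2\}$ has $\mu$-measure at least $1/2$, hence $\hat\nu$-measure $\gtrsim1$. By Theorem \ref{known}(a), its $\MA(0)$-measure is $\gtrsim1$, and so it contains a point where $\sup\chi-\chi\lesssim1$. Therefore $\mu\gtrsim\hat\nu$ everywhere.

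Now \eqref{Wep} gives $W_\ep\lesssim\Theta$. Since $V$ preserves $\mu$,
\[
\partial_tH=\int V\Big(\log\frac\mu{\hat\nu}\Big)\mu=-\int(\dv_\nu V-\partial_t\log I)\,\mu .
\]
By \eqref{theta} and the fact that $\Theta\ge0$, we conclude that
\[
|\partial_tH|^2\lesssim\int\big(\psi_{V\bar V}+|A|^2_{\omega_\phi}\big)\nu\lesssim W_\ep/\ep\lesssim\Theta/\ep.\qedhere
\]
\end{proof}

\begin{prop}\label{area}
We have $\int_{|t|<\rho}\omega_\WP\lesssim\lambda(\rho)^2$.
\end{prop}
\begin{proof}
By Proposition \ref{expansion}, the integral of $\sqrt\Theta$ along a radius of the disc $|t|\le\rho$ is $\lesssim\lambda(\rho)$. Choose $\ep=K\lambda(\rho)^2$ with a large fixed $K$; then $\ep\le1/2$ for small $\rho$. By Lemma \ref{step}, $H$ varies by at most $1$ along any part of a radius on which $H\le\Lambda+2$. By Lemma \ref{start} and continuity, $H\le\Lambda+1$ on the whole punctured disc. Hence $W_\ep\le K'\Theta$ there, with $K'$ independent of $\rho$.

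Let $M(x)$ be the mean over the circle $|t|=e^x\le\rho$ of the function
\[
u=D_\ep-D_0+K'\log\frac{I}{I(0)} .
\]
By \eqref{diff}, $\dtt u\le-W$. So $M$ is concave. It is bounded below, hence nonincreasing, and therefore
\[
-M'(x)\gtrsim\int_{|t|<e^x}\omega_\WP .
\]
Lemma \ref{start} gives $M\le\Lambda\ep$. From $D_\ep\ge D_0$ and \eqref{gamma} we get $-M(\log\rho)\lesssim\lambda(\rho)^2$. Integrating $-M'$ from $\log(\rho/2)$ to $\log\rho$ yields $\int_{|t|<\rho/2}\omega_\WP\lesssim\lambda(\rho)^2\asymp\lambda(\rho/2)^2$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{sharp}}\label{s-proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (iii) is Proposition \ref{minexp}. By Theorem \ref{GH} and Theorem \ref{known}(b), a path from $t$ to $0$ of Weil--Petersson length $\ell$ gives $\dGH(X_t,X_0)\lesssim\ell^{1/n}$.

In the situation of (ii), Propositions \ref{WTheta} and \ref{radial} give $W\asymp\lambda^2/|t|^2$. The radial path then has length $\asymp\lambda(t)$, and (ii) follows.

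The first estimate in (i) is Proposition \ref{area}. For the second, let $|t|=\rho$. Join $t$ to $t/2$ by two segments which meet at a point of the disc with center $3t/4$ and radius $\rho/8$. The mean length of these paths is at most a constant times
\[
\int_{\rho/2\le|x|\le\rho}\sqrt{W(x)}\,\Big(\frac1{|x-t|}+\frac1{|x-t/2|}\Big)\sqrt{-1}\,dx\wedge d\bar x .
\]
By Lemma \ref{poly}, for a large fixed $M$ the discs of radius $\rho^M$ about $t$ and $t/2$ contribute $O(\lambda(\rho))$. By the Cauchy--Schwarz inequality and Proposition \ref{area}, the rest contributes $O(\lambda(\rho)|\log\rho|^{1/2})$. Repeating this at $t/2,t/4,\dots$, we obtain a path from $t$ to $0$ of length $\lesssim\lambda(\rho)|\log\rho|^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The reduced Bernstein--Sato polynomial of an isolated weighted homogeneous singularity has simple roots. So the upper bounds follow from Theorem \ref{main}(ii) and (iii). We prove the lower bound at a conical point $p$, writing $\alpha=\ta_p$.

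\emph{Step 1: periods.} Let $F_t$ be the intersection of $X_t$ with a Milnor ball at $p$, and let $\Omega=dz_0\wedge\dots\wedge dz_n/dt$. By Theorem \ref{known}(d), $|\Omega|_\KE\lesssim1$ on $F_t$. By homogeneity, the class of $\Omega$ in $H^n(F_t)$ is $t^{\alpha-1}$ times a flat section.

Steenbrink \cite{Ste77} shows that this class is nonzero and lies in the last nonzero step of the Hodge filtration. It has weight $n$ if $\alpha\notin\ZZ$, and weight $n+1$ if $\alpha\in\ZZ$. The weight $n$ part is the image of $H^n_c(F_t)$, and it is polarized by the intersection form. This leaves two cases.
\begin{enumerate}[(a)]
\item If $\alpha\notin\ZZ$, then $\Omega$ is exact on $\partial F_t$. Every compactly supported closed form $\Omega'$ cohomologous to $\Omega$ has $|\int\Omega'\wedge\bar\Omega'|\asymp|t|^{2\alpha-2}$.
\item If $\alpha\in\ZZ$, the period of $\Omega$ over some fixed cycle in $\partial F_t$ has absolute value $\asymp|t|^{\alpha-1}$.
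\end{enumerate}

\emph{Step 2: the neck.} Let $t_i\to0$, and let $\delta_i\to0$ be positive numbers with $\delta_i\ge\dGH(X_{t_i},X_0)$. It suffices to prove $\delta_i^n\gtrsim|t_i|^{\alpha-1}$ along a subsequence.

Choose $O(\delta_i)$-approximations from $X_0$ to $X_{t_i}$. Along a subsequence they converge to an isometry of $X_0$. Composing with its inverse, we obtain points $p_i\in X_{t_i}$ tending to $p$ in $\cX$, such that $(X_{t_i},p_i)$ is $O(\delta_i)$-close to $(X_0,p)$.

Let $C(Y)$ be the tangent cone at $p$, which is unique \cite{DS17}. For large $K$ and small $\rho_0$, the ball $B(p_i,10\rho)$ rescaled by $\rho^{-1}$ is as close as we wish to the ball in $C(Y)$, for every $\rho\in[K\delta_i,\rho_0]$. Since $Y$ is smooth, regularity for noncollapsed Einstein metrics \cite{CC97} shows that the rescaled annuli with radii $\rho/4$ and $4\rho$ are $C^2$-close to the conical annulus. As in \cite{AC91}, these annuli fit together into a cylinder $Y\times[K\delta_i,\rho_0]$, and the transition maps are close to isometries of $Y$. The same holds on $X_0$, with the interval $(0,\rho_0]$.

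Let $M_i$ be the domain containing $p_i$ which is bounded by the inner end of the cylinder. Let $M_i'$ be its union with the first annulus. Then $M_i'$ has volume $\lesssim\delta_i^{2n}$. Beyond the outer end the convergence is smooth, so $F_{t_i}\setminus M_i$ is diffeomorphic to $F_0\setminus\{p\}$. In particular, the inclusions of $\partial F_{t_i}$ and of $Y$ into $F_{t_i}\setminus M_i$ induce isomorphisms on homology.

\emph{Step 3: conclusion.} In case (b), move the cycle into the first annulus. Its class in $H_n(Y)$ stays in a finite set, because the isometry group of $Y$ is compact. So it has a representative of volume $\lesssim\delta_i^n$, and $|t_i|^{\alpha-1}\lesssim\delta_i^n$.

In case (a), we have $\Omega=d\beta$ on $F_{t_i}\setminus M_i$. On the first annulus, by scaling, $\Omega$ also has a primitive $\beta_0$ with $|\beta_0|\lesssim\delta_i$. Let $\zeta$ vanish near $M_i$ and equal $1$ outside a compact subset of $M_i'$, with $|d\zeta|\lesssim\delta_i^{-1}$. The forms
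\[
\Omega'=\Omega-d(\zeta\beta),\qquad\Omega''=\Omega-d(\zeta\beta_0)
\]
are closed and compactly supported in $M_i'$, and they differ there by an exact form. The first is cohomologous to $\Omega$ on $F_{t_i}$, and the second is uniformly bounded. By Stokes' theorem,
\[
|t_i|^{2\alpha-2}\asymp\Big|\int\Omega'\wedge\bar\Omega'\Big|=\Big|\int\Omega''\wedge\bar\Omega''\Big|\lesssim\delta_i^{2n}.\qedhere
\]
\end{proof}

\section{Appendix}

\begin{lem}\label{poly}
In the setting of Theorem \ref{main}, $W(t)\lesssim|t|^{-B}$ for some $B$.
\end{lem}
\begin{proof}
Let $z(t)\in Z$ be the Hilbert point of $X_t$ in our frame. Let $O\subset Z\times(C\setminus\{0\})$ be the image of the map $(g,t)\mapsto(g\,z(t),t)$, where $g\in\SL(N+1)$. The set $O$ is constructible, and its fibers are closed by Theorem \ref{known}(b). After removing finitely many values of $t$, it is therefore closed. By generic smoothness and equivariance, we may also assume that the map onto $O$ is smooth, hence open.

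Let $\Sigma\subset Z$ be a compact semialgebraic set containing the compact set of Theorem \ref{known}(b), and fix a small $\rho_0$. The set $O\cap(\Sigma\times\{\rho\le|t|\le\rho_0\})$ is compact. By openness, its points have preimages with $\|g\|\le R$, for some finite $R$. The infimum of such $R$ is a semialgebraic function of $\rho$, so it is bounded by a power of $1/\rho$.

It follows that, after applying an automorphism of $X_t$, some orthonormal basis is a scalar multiple of $gs$, with $\|g\|$ and $\|g^{-1}\|$ bounded by a power of $1/|t|$. By Theorem \ref{known}(b), the ratio of the maximum of $\mu_\KE/\nu$ to its minimum is bounded by a power of $1/|t|$. Both measures have mass $\asymp1$, so the same bound holds for $\sup\mu_\KE/\nu$. Corollary \ref{compare}(b) and Proposition \ref{expansion} now give the claim.
\end{proof}

\end{document}
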